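\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Renormalization group method and canonical perturbation theory
at all orders: equivalence and rate of divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The renormalization group method turns a naive perturbation series into an
approximate solution valid for long times. We apply it to Hamiltonian systems
whose integrable part is an arbitrary function of the actions, near resonant
as well as nonresonant actions. We show that an explicit rule for the
constants of integration reproduces Hori's canonical perturbation theory at
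every order, whereas the customary rule can give a non-Hamiltonian equation.
For a linear integrable part with Diophantine exponent $\tau$, the common
series generically has Gevrey order exactly $1+\tau$. It diverges even for
almost every cubic or quartic potential coupling nonresonant oscillators.
Almost all of these polynomial Hamiltonians therefore have a divergent
Birkhoff normal form.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Nearly integrable systems are usually studied through expansions in a small
parameter, and a direct expansion is spoiled at long times by secular terms.
The renormalization group (RG) method \cite{cgo,kunihiro} absorbs these terms
into the constants of integration. For Hamiltonian systems, canonical
perturbation theory \cite{hori,deprit} avoids them by a symplectic change of
variables.

Yamaguchi and Nambu \cite{yn} showed that the two methods agree to second
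order when the integrable part is linear in the actions. They conjectured
agreement at higher orders, and expected the methods to differ for a nonlinear
integrable part. The RG equation was later identified with a normal form of
the vector field, at low orders by DeVille \emph{et al} \cite{deville} and at
all orders by Chiba \cite{chiba}, who also gave finite-order error estimates
and described the freedom in the constants of integration. Kuniba and
Motohashi \cite{km} recently gave a formal all-order construction for
semisimple or nilpotent linear parts. These identifications concern
perturbations of linear flows, and a normal form of a Hamiltonian vector field
need not be Hamiltonian. For frequencies depending on the actions, a
second-order RG calculation is found in \cite{tzenov}.

In this paper we first prove the conjecture of \cite{yn} and extend it to
arbitrary integrable parts. We identify the choice of integration constants
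which gives canonical perturbation theory, and show that the choice matters.

We then determine how fast the common series diverges. For nonresonant
oscillators this series is the Birkhoff normal form. P\'erez-Marco \cite{pm}
proved that it is either always convergent or generically divergent, Gong
\cite{gong} and Fayad \cite{fayad} constructed divergent examples, and
Krikorian \cite{krikorian} proved generic divergence in the analytic class.
Those divergence results use perturbations with infinitely many adjustable
coefficients. We prove divergence for almost every \emph{cubic or quartic
potential}, for every nonresonant frequency vector, and find the exact Gevrey
order for two degrees of freedom. To our knowledge neither statement was
known.

We use action-angle coordinates $x=(I,\theta)$ with $N$ degrees of freedom,
the bracket
$\{f,g\}=\partial_\theta f\cdot\partial_I g-\partial_I f\cdot\partial_\theta g$,
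and the Hamiltonian
\begin{equation}
  \label{eq:model}
  H=H_0(I)+\ep H_1(I,\theta),\qquad \omega(I)=\partial H_0/\partial I .
\end{equation}
Fix an action $I_*$ and put
$\Lambda=\{k\in\mathbb Z^N:k\cdot\omega(I_*)=0\}$ and $|k|=\sum_j|k_j|$.
For $f=\sum_k f_k(I)\ee^{\ii k\cdot\theta}$ we write
\[
  \av{f}=\sum_{k\in\Lambda}f_k(I)\ee^{\ii k\cdot\theta},\qquad
  Lf=\omega(I)\cdot\partial_\theta f ,
\]
and call $f$ \emph{resonant} if $f=\av f$. We treat two cases together.
\begin{itemize}
\item[(A)] $H_0$ is any smooth function, $I_*$ is any point, and $H_1$ is a
trigonometric polynomial in $\theta$ with smooth coefficients. We work with
such polynomials, defined on a neighbourhood of $I_*$ which may depend on the
order in $\ep$.
\item[(B)] $H_0=\omega\cdot I$, we work with smooth functions periodic in
$\theta$, and for some $\gamma>0$ and $\tau\ge0$
\begin{equation}
  \label{eq:dioph}
  |k\cdot\omega|\ge\gamma|k|^{-\tau}\qquad(k\notin\Lambda).
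\end{equation}
\end{itemize}
In both cases $L$ is invertible on the functions with $\av f=0$. Series in
$\ep$ are formal unless we estimate them.

We describe the secular terms in section \ref{sec:naive} and renormalize them
in section \ref{sec:ren}. Section \ref{sec:cp} contains the comparison with
canonical perturbation theory. We find the growth of the series in section
\ref{sec:growth}, and treat polynomial potentials in section \ref{sec:poly}.

\section{Naive Solution}
\label{sec:naive}

The equation of motion is $\dot x=X_H(x)$, where $X_f=\{x,f\}$. The RG
equation will have to be expanded in the same way, so we consider more
generally
\begin{equation}
  \label{eq:general}
  \dot x=X_{H_0}(x)+\sum_{n\ge1}\ep^nR_n(x),\qquad
  x=\sum_{n\ge0}\ep^nx^{(n)} .
\end{equation}
The solution at order $\ep^0$ is
$x^{(0)}=(\alpha_0,\beta_0+\omega(\alpha_0)t)$, with constants of integration
$\chi_0=(\alpha_0,\beta_0)$. The equation at order $\ep^n$ is
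\begin{equation}
  \label{eq:order-n}
  \dot x^{(n)}=A(\alpha_0)x^{(n)}+R_n(x^{(0)})+g_n,\qquad
  A=\begin{pmatrix}0&0\\ \partial\omega/\partial I&0\end{pmatrix}.
\end{equation}
Here $g_n$ is a polynomial in $x^{(1)},\dots,x^{(n-1)}$, whose coefficients
are derivatives of $X_{H_0}$, $R_1,\dots,R_{n-1}$ evaluated at $x^{(0)}$.
Since $A^2=0$, equation (\ref{eq:order-n}) is solved by two quadratures.

We call a function of $(t,\chi_0)$ \emph{slow} if it is annihilated by a
finite product
\[
  \Pi(\partial_t)=\prod_j\bigl(\partial_t-\ii k^{(j)}\cdot\omega(\alpha_0)\bigr),
  \qquad k^{(j)}\in\Lambda ,
\]
where the $k^{(j)}$ are independent of $\chi_0$ and may be repeated. At
$\alpha_0=I_*$, and everywhere if $H_0$ is linear, a slow function is a
polynomial in $t$. For nonlinear $H_0$ the definition also covers terms such
as $(\ee^{\ii k\cdot\omega t}-1)/(\ii k\cdot\omega)$ with $k\in\Lambda$, which
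become secular as $\alpha_0\to I_*$. Sums, products, time derivatives and time
integrals of slow functions are slow.

A function $f(x^{(0)}(t))$ is slow if $f$ is resonant. Conversely, if
$\Pi(\partial_t)$ annihilates it, then Fourier expansion in $\beta_0$ gives
$\Pi(\ii k\cdot\omega(\alpha_0))f_k(\alpha_0)=0$. For $k\notin\Lambda$ the
first factor does not vanish near $I_*$, so $f$ is resonant.

Now suppose that $R_1,\dots,R_{n-1}$ are resonant and
$x^{(1)},\dots,x^{(n-1)}$ are slow. Then $g_n$ is slow. By
(\ref{eq:order-n}), $x^{(n)}$ is slow exactly when $R_n(x^{(0)})$ is slow.
Induction on $n$ consequently gives the following.

\begin{lemma}
\label{lem:slow}
The naive solution of (\ref{eq:general}) is slow at every order if and only if
every $R_n$ is resonant.
\end{lemma}

\section{Renormalization of Secular Terms}
\label{sec:ren}

We return to $\dot x=X_H$. Each order brings new constants of integration,
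which we fix by $x^{(n)}(0)=u_n(\chi_0)$. Thus
\[
  x(0)=U(\chi_0),\qquad U(\chi)=\chi+\sum_{n\ge1}\ep^nu_n(\chi).
\]
The renormalized constants $\chi(t)=(\alpha(t),\beta(t))$ are defined by
writing the naive solution at time $t$ in the form which it has at time zero,
\begin{equation}
  \label{eq:ren-sol}
  x(t)=U(\chi(t)),\qquad \chi(0)=\chi_0 .
\end{equation}
As in \cite{yn}, $\beta(t)$ includes the unperturbed rotation. We call $U$ a
\emph{scheme} if $\chi(t)$ is slow at every order, so that the constants
absorb the secular terms and no fast oscillation.

Differentiating (\ref{eq:ren-sol}) gives the RG equation
\begin{equation}
  \label{eq:rge}
  \dot\chi=R(\chi)=X_{H_0}(\chi)+\sum_{n\ge1}\ep^nR_n(\chi),\qquad
  \frac{\partial U}{\partial\chi}\,R=X_H\circ U .
\end{equation}
At order $\ep^n$ the last relation reads
\begin{equation}
  \label{eq:rec}
  R_n+(L-A)u_n=G_n ,
\end{equation}
where $G_n$ is determined by $X_H$ and by the $u_j,R_j$ with $j<n$. By lemma
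\ref{lem:slow}, $U$ is a scheme exactly when all $R_n$ are resonant. The
matrix $A$ depends only on the actions, so it commutes with $L$ and with
$\av{\cdot}$. Using $A^2=0$, we find that $R_n$ is resonant exactly when
\begin{equation}
  \label{eq:un}
  u_n-\av{u_n}=(L^{-1}+AL^{-2})(G_n-\av{G_n}).
\end{equation}
There is therefore one and only one scheme for each choice of the resonant
parts $\av{u_1},\av{u_2},\dots$

The customary choice is $\av{u_n}=0$, which we call the \emph{minimal scheme}.
It makes $\chi(t)$ the whole slow part of $x(t)$, and is the action-angle form
of the convention of \cite{km}.

We introduce another choice. There is a unique formal vector field
$Y=\sum_{n\ge1}\ep^nY_n$ with $U(\chi)=\exp(Y\cdot\nabla)\chi$, because this
relation says that $u_n-Y_n$ is a function of lower orders. We impose
\begin{equation}
  \label{eq:log}
  \av{Y}=0,\qquad\text{that is,}\quad
  \av{u_1}=0,\quad \av{u_2}=\tfrac12\av{(u_1\cdot\nabla)u_1},\quad\dots
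\end{equation}
This fixes each $\av{u_n}$ from lower orders, and so defines a unique
\emph{logarithmic scheme}. The rule makes no reference to the symplectic
structure.

\section{Comparison with Canonical Perturbation Theory}
\label{sec:cp}

Hori's theory \cite{hori} seeks a generator $S=\sum_{n\ge1}\ep^nS_n$ with
$\av S=0$ such that
\[
  K=\ee^{D_S}H=H_0+\sum_{n\ge1}\ep^nK_n,\qquad D_Sf=\{f,S\},
\]
is resonant. Put $W=LS=-D_SH_0$. Then $K=H_0-W+F$, where
\begin{equation}
  \label{eq:F}
  F=\sum_{n\ge1}\ep^nF_n=\ep\,\ee^{D_S}H_1-\sum_{p\ge1}\frac{D_S^pW}{(p+1)!}.
\end{equation}
Since $F_n$ involves only $S_1,\dots,S_{n-1}$, the unique solution is
\begin{equation}
  \label{eq:hori}
  K_n=\av{F_n},\qquad W_n=F_n-\av{F_n},\qquad S_n=L^{-1}W_n .
\end{equation}
When $\Lambda=\{0\}$ and $H_1=\sum_kh_k\ee^{\ii k\cdot\theta}$, this gives the
familiar formula
\begin{equation}
  \label{eq:K2}
  K_2=\tfrac12\av{\{W_1,S_1\}}
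  =-\frac12\sum_{k\ne0}k\cdot\partial_I
  \left(\frac{h_kh_{-k}}{k\cdot\omega(I)}\right),
\end{equation}
which we need later.

The map $U_S(\chi)=\ee^{D_S}\chi$ is symplectic, so it transforms $X_H$ into
$X_K$. This vector field is resonant, and hence $U_S$ is a scheme. Its
logarithm is $Y=X_S$, and $\av Y=X_{\av S}=0$. By the uniqueness found in
section \ref{sec:ren}, $U_S$ is the logarithmic scheme.

Let $U$ be any other scheme, and write $U=U_S\circ T$ with
$T(\chi)=\chi+\sum\ep^nv_n(\chi)$. Then $T$ satisfies (\ref{eq:rge}) with
$X_K$ in place of $X_H$. If $v_1,\dots,v_{n-1}$ are resonant, so is the
corresponding $G_n$, and (\ref{eq:un}) shows that $v_n$ is resonant.
Conversely, any $T$ with resonant $v_n$ transforms $X_K$ into a resonant
vector field, and so gives a scheme.

For the minimal scheme we have $v_1=0$ and
$v_2=-\frac12\av{\{\{\chi,S_1\},S_1\}}$. To see the effect of $v_2$, take
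$N=2$, $I_*=0$ and
\[
  H=I_1+\sqrt2\,I_2+\tfrac{\mu}{2}I_1^2
   +\ep\left(\tfrac12I_1^2+I_1I_2\cos\theta_1\right),\qquad \mu=0\text{ or }1 .
\]
Here $\Lambda=\{0\}$, so $K$ and the $v_n$ depend only on the actions. We have
$K_1=I_1^2/2$ and $S_1=\zeta\sin\theta_1$ with $\zeta=I_1I_2/(1+\mu I_1)$, so
that $\{\{I_1,S_1\},S_1\}=\zeta\,\partial\zeta/\partial I_1$ and
$\{I_2,S_1\}=0$. The action part of $T$ is thus
\[
  T_I(\alpha)=\alpha+\ep^2(a(\alpha),0)+O(\ep^3),\qquad
  a(\alpha)=-\frac{\alpha_1\alpha_2^2}{2(1+\mu\alpha_1)^3}.
\]
The RG equation is $\dot\alpha=0$ together with
\[
  \dot\beta=(\nabla K)(T_I(\alpha))
  =\nabla K(\alpha)+\ep^{3-\mu}(a(\alpha),0)+O(\ep^{4-\mu}).
\]
Since $\partial a/\partial\alpha_2\not\equiv0$, the right-hand side is not a
gradient. We have consequently proved the following.

\begin{theorem}
\label{thm:equiv}
In cases (A) and (B) the following statements hold.
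\begin{itemize}
\item[(i)] At every order in $\ep$, the renormalized solution and the RG
equation of the logarithmic scheme are those of Hori's theory:
$x=\ee^{D_S}\chi$ and $\dot\chi=\{\chi,K\}$.
\item[(ii)] The schemes are exactly the maps $U_S\circ T$ where
$T-\mathrm{id}=O(\ep)$ is resonant.
\item[(iii)] The RG equation of the minimal scheme can fail to be Hamiltonian
for the canonical bracket, at order $\ep^3$ for linear $H_0$ and at order
$\ep^2$ for nonlinear $H_0$.
\end{itemize}
\end{theorem}

The result of \cite{yn} is statement (i) for linear $H_0$, truncated at
$\ep^2$. From now on we use the logarithmic scheme, so that $R_n=X_{K_n}$.

\section{Growth of Higher Orders}
\label{sec:growth}

Let $N\ge2$ and $H_0=\omega\cdot I$ with $\omega\ne0$. The \emph{Gevrey order}
of a sequence $c_n\ge0$ is $\limsup\log c_n/(n\log n)$, and the
\emph{Diophantine exponent} of $\omega$ is
\[
  \tau(\omega)=\limsup_{k\notin\Lambda,\ |k|\to\infty}
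  \frac{\log(1/|k\cdot\omega|)}{\log|k|}\in[0,\infty].
\]
In this section $\tau(\omega)$ is finite, so (\ref{eq:dioph}) holds for every
$\tau>\tau(\omega)$. Let $\mathcal D$ be a ball of real actions and
$\mathcal D_\rho$ its complex $\rho$-neighbourhood. For $0\le d<1$ put
\[
  \|f\|_d=\sum_k\ \sup_{\mathcal D_{(1-d)\rho}}|f_k|\;\ee^{(1-d)\rho|k|}.
\]
We take $H_1$ in the Banach space $\mathcal H$ of real analytic functions with
$\|H_1\|_0<\infty$. The letter $C$ denotes constants independent of the order.

We begin with an upper bound. For $d'<d$ and any first derivative $\partial$,
Cauchy's inequality and (\ref{eq:dioph}) give
\[
  \|\partial f\|_d\le C(d-d')^{-1}\|f\|_{d'},\qquad
  \|L^{-1}f\|_d\le C(d-d')^{-\tau}\|f\|_{d'},
\]
the latter for $\av f=0$. We use Nagumo's norms \cite{nagumo},
$[f]_j=\sup_{0<d<1}d^j\|f\|_d$ for real $j\ge0$. The choice
$d'=d(j+1)/(j+2)$ yields
\begin{equation}
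  \label{eq:nagumo}
  [\partial f]_{j+1}\le C(j+2)[f]_j,\qquad
  [L^{-1}f]_{j+\tau}\le C(j+2)^\tau[f]_j ,
\end{equation}
and clearly $[fg]_{j+l}\le[f]_j[g]_l$. Put
\[
  s=\tau+1,\qquad j_n=(\tau+2)(n-1),\qquad |f|_n=[f]_{j_n}/(n-1)!^{\,s}.
\]
Since $j_a+j_b+\tau+2=j_{a+b}$, we obtain for $a,b\ge1$ and $\av g=0$
\begin{equation}
  \label{eq:bracket}
  |\{f,L^{-1}g\}|_{a+b}
  \le C_1\frac{a\,b^s(a-1)!^{\,s}(b-1)!^{\,s}}{(a+b-1)!^{\,s}}|f|_a|g|_b
  \le C_1|f|_a|g|_b .
\end{equation}
The last step uses $a\le a^s$ and $a!\,b!\le(a+b-1)!$.

Let $\phi(z)=\sum_{n\ge1}|F_n|_nz^n$. As $|W_n|_n\le|F_n|_n$, equations
(\ref{eq:F}) and (\ref{eq:bracket}) imply, coefficient by coefficient,
\[
  \phi\le\|H_1\|_0\,z\,\ee^{C_1\phi}+\phi\,(\ee^{C_1\phi}-1).
\]
The $n$th coefficient on the right involves only lower coefficients of $\phi$.
Hence $\phi$ is majorized by the solution of the corresponding equation which
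vanishes at $z=0$, and this solution is analytic by the implicit function
theorem. Thus $|F_n|_n\le C^n$. By (\ref{eq:hori}) and (\ref{eq:nagumo}),
\begin{equation}
  \label{eq:upper}
  \|K_n\|_{1/4}+\|S_n\|_{1/4}\le C_2^n\,n!^{\,\tau+1}.
\end{equation}
The constant $C_2$ depends on $H_1$ only through a bound for $\|H_1\|_0$, and
the reality of $H_1$ was not used.

Next we show that the exponent cannot be lowered. Fix $C$ and
$\sigma<1+\tau(\omega)$, and consider the closed set of $H_1\in\mathcal H$ for
which
\begin{equation}
  \label{eq:closed}
  \|R_n\|_{1/2}\le C^nn^{\sigma n}\qquad\text{for all }n\ge1 .
\end{equation}
Suppose that it contains a ball with centre $G$. The map
$H_1\mapsto R_n[H_1]$ is a continuous homogeneous polynomial of degree $n$, so
$R_n[H_1]$ is the coefficient of $\xi^n$ in $R_n[G+\xi H_1]$. By Chebyshev's
inequality, this coefficient is at most $(2/\xi_0)^n$ times the supremum over
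$-\xi_0\le\xi\le\xi_0$. Therefore (\ref{eq:closed}) holds, with another $C$,
on any given bounded subset of $\mathcal H$.

We test this on the bounded family
\[
  H_1=I_j(1+\eta\cos\psi),\qquad \psi=k\cdot\theta,\qquad \eta=\ee^{-\rho|k|},
\]
where $k\notin\Lambda$ and $j$ is chosen with $|k_j|\ge|k|/N$. The recursion
(\ref{eq:hori}) stays among the functions $I_jf(\psi)$. Hence
$K=\omega\cdot I+\kappa(\ep)I_j$, and $U_S$ conjugates the circle flow
$\dot\psi=k\cdot\omega+\ep k_j(1+\eta\cos\psi)$ to the rotation with frequency
$k\cdot\omega+k_j\kappa$. The period $\oint\dd\psi/\dot\psi$ is preserved
order by order. With $z=\ep k_j/(k\cdot\omega)$ this gives
\[
  1+\frac{k_j\kappa}{k\cdot\omega}=\sqrt{(1+z)^2-\eta^2z^2}
  =1+z-\sum_{p\ge1}c_p\frac{\eta^{2p}z^{2p}}{(1+z)^{2p-1}},
\]
where $c_1=1/2$ and all $c_p>0$. The contributions of the sum to $z^n$ all
have the same sign. For $n\ge2$ we therefore have
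\[
  |\partial K_n/\partial I_j|\ge
  \tfrac12\,\ee^{-2\rho|k|}\,|k_j/(k\cdot\omega)|^{n-1}.
\]
Choose $\tau'$ with $\sigma-1<\tau'<\tau(\omega)$. Infinitely many
$k\notin\Lambda$ satisfy $|k\cdot\omega|\le|k|^{-\tau'}$. For these, and
$n=|k|$, the lower bound exceeds $C^{-n}n^{(1+\tau')n}$, which contradicts
(\ref{eq:closed}). Each set (\ref{eq:closed}) is thus nowhere dense. Taking a
countable union over $C$ and $\sigma$, we arrive at the following.

\begin{theorem}
\label{thm:growth}
Let $N\ge2$ and let $\omega\ne0$, resonant or not, have
$\tau(\omega)<\infty$. For every $H_1\in\mathcal H$, the coefficients
$\|R_n\|_{1/2}$ of the RG equation have Gevrey order at most
$1+\tau(\omega)$. Outside a meagre subset of $\mathcal H$, the order equals
$1+\tau(\omega)$.
\end{theorem}

The divergent series still gives very accurate solutions. Truncate $S$ and $K$
at order $m$, and let $U^{[m]}$ be the time-one map of $S^{[m]}$. For complex
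$|\ep|\le\ep_m=(2C_2m^s)^{-1}$, estimate (\ref{eq:upper}) bounds $S^{[m]}$ and
$K^{[m]}-H_0$ by $2C_2|\ep|$. For large $m$, the function
$H\circ U^{[m]}-K^{[m]}$ is then holomorphic and uniformly bounded on the
complex domain with $d=1/2$. It is $O(\ep^{m+1})$, so Schwarz's lemma bounds it
by $C(|\ep|/\ep_m)^{m+1}$. This is at most $C\ee^{-m}$ for
$m=\lfloor(2\ee C_2|\ep|)^{-1/(\tau+1)}\rfloor$. If $\Lambda=\{0\}$, then
$K^{[m]}$ depends only on the actions, and two integrations in time show that
the exact and the renormalized solution with the same initial value differ by
at most $C\ee^{-m/2}$ for $|t|\le\ee^{m/4}$. The exponent $1/(\tau+1)$ is the
one known for other normalization procedures \cite{fasso,poschel}.

\section{Divergence for Cubic and Quartic Potentials}
\label{sec:poly}

The lower bound above uses arbitrarily high harmonics, so it does not apply to
the polynomial models on which the RG method is normally used. We now consider
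\begin{equation}
  \label{eq:osc}
  H=\sum_{j=1}^N\frac{\omega_j}{2}(p_j^2+q_j^2)+\ep V(q),\qquad N\ge2 .
\end{equation}
Here the $\omega_j$ are rationally independent, and $V$ is a real homogeneous
polynomial of degree $r+2$, with $r=1$ or $2$. No Diophantine condition is
assumed. With $q_j=\sqrt{2I_j}\sin\theta_j$ and $p_j=\sqrt{2I_j}\cos\theta_j$
we are in case (A).

The recursion (\ref{eq:hori}) stays among polynomials in $(q,p)$, and $K_n$ is
a homogeneous polynomial in $I$ of degree $1+rn/2$ (zero if $rn$ is odd). At
$\ep=1$, $K$ is the Birkhoff normal form $B=\sum_\nu B_\nu I^\nu$, which does
not depend on the near-identity formal symplectic map used to reach it
\cite{sm}. We write
\[
  \ord B=\limsup_{|\nu|\to\infty}\frac{\log|B_\nu|}{|\nu|\log|\nu|},\qquad
  \tau_{ij}=\tau(\omega_i,\omega_j)\in[1,\infty].
\]
The bound $\ord B\le1+\tau(\omega)$ is deduced from (\ref{eq:upper}) in the
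appendix. We prove $\ord B\ge1+\tau_{12}$ for almost every $V$ in four steps.
The first step follows P\'erez-Marco's use of polynomial dependence \cite{pm}.
The others exploit resonances accumulating at the origin, an idea which goes
back to Poincar\'e and also underlies the examples of \cite{fayad}.

\paragraph{Reduction to a second variation.}
Suppose that $\ord B<1+\tau_{12}$ for a set of $V$ of positive Lebesgue
measure. Then there are $\sigma<1+\tau_{12}$, a constant $C$ and a bounded set
$\mathcal E$ of positive measure on which
\begin{equation}
  \label{eq:hyp}
  |B_\nu|\le C^{|\nu|}|\nu|^{\sigma|\nu|}\qquad\text{for all }\nu\ne0 .
\end{equation}
Each $B_\nu$ is a polynomial of degree at most $2|\nu|$ in the coefficients of
$V$. The Remez inequality \cite{bg} states that a polynomial $P$ on a convex
body $\mathcal C\subset\mathbb R^M$ containing $\mathcal E$ satisfies
\[
  \sup_{\mathcal C}|P|\le
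  \bigl(4M\operatorname{vol}\mathcal C/\operatorname{vol}\mathcal E\bigr)^{\deg P}
  \sup_{\mathcal E}|P| .
\]
So (\ref{eq:hyp}) holds, with another $C$, on any given ball, and in
particular for
\begin{equation}
  \label{eq:Vdelta}
  V_\delta=\omega_1q_1^{r+2}+\omega_2q_2^{r+2}+\delta\,q_1^2q_2^r,\qquad
  -1\le\delta\le1 .
\end{equation}
Let $B^{(2)}$ be the coefficient of $\delta^2$ in the normal form for
$V_\delta$. By Markov's inequality $|P''(0)|\le(\deg P)^4\sup_{[-1,1]}|P|$, it
also satisfies (\ref{eq:hyp}). It therefore suffices to prove
$\ord B^{(2)}\ge1+\tau_{12}$. The oscillators with $j\ge3$ decouple, and we
drop them.

\paragraph{Explicit form of the second variation.}
Near the origin, the oscillator $h=\frac12(p^2+q^2)+q^{r+2}$ has analytic
Birkhoff coordinates, with action $J$ and angle $\varphi$. Its frequency is
\[
  \Omega(J)=1+cJ+O(J^2),\qquad c=-\tfrac{15}{2}\ \ (r=1),\qquad c=3\ \ (r=2).
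\]
Let $P_m(J)$ and $\tilde P_m(J)$ be the squared moduli of the coefficients of
$\ee^{\ii rm\varphi}$ in $q^r$ and in $q^2$ respectively. They extend
analytically to $J=0$. We show in the appendix that, for $m\ne0$,
\begin{equation}
  \label{eq:Pm}
  P_m=\frac{4\Omega^4m^2Q^{|m|}}{(1-Q^{|m|})^2},\qquad
  \tilde P_m=\begin{cases}\frac19(m^2\Omega^2-1)^2P_m&(r=1),\\ P_m&(r=2),\end{cases}
\end{equation}
where $Q(J)=2^{-r-2}J^r(1+O(J))$ is analytic. In particular
$|P_m|,|\tilde P_m|\le C2^{-|m|}$ for all $m$ on a fixed complex disc.

For $V=V_\delta$ and $\ep=1$ the Hamiltonian is
$\omega_1h(q_1,p_1)+\omega_2h(q_2,p_2)+\delta q_1^2q_2^r$. We pass to the
Birkhoff coordinates of both oscillators and apply (\ref{eq:hori}) with
$\delta$ as the small parameter. This can be done among formal power series at
the origin, since every divisor has a nonzero constant term. By the uniqueness
of $B$, formula (\ref{eq:K2}) gives
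\begin{equation}
  \label{eq:B2}
  B^{(2)}=-\frac12\sum_{l\in\mathbb Z^2\setminus\{0\}}l\cdot\partial_J
  \left(\frac{\tilde P_{l_1}(J_1)P_{l_2}(J_2)}
  {\omega_1\Omega(J_1)\,(l_1-l_2w(J_1,J_2))}\right),
\end{equation}
where
\[
  w(J_1,J_2)=\lambda\,\Omega(J_2)/\Omega(J_1),\qquad
  \lambda=-\omega_2/\omega_1 .
\]
The numerator is divisible by $J_1^{r|l_1|}J_2^{r|l_2|}$, so finitely many $l$
contribute to each Taylor coefficient.

\paragraph{An isolated pole.}
Take $\tau'=1$ if $\tau_{12}=1$, and any $1<\tau'<\tau_{12}$ otherwise. By
Hurwitz's theorem in the first case, and by the definition of $\tau_{12}$ in
the second, infinitely many reduced fractions $a/b$ with $b>0$ satisfy
\begin{equation}
  \label{eq:Delta}
  \Delta=|a/b-\lambda|\le b^{-1-\tau'}/\sqrt5 .
\end{equation}
We let $b\to\infty$ along these, with constants independent of $b$.

Let $f(z)$ be the coefficient of $J_2^{rb-1}$ in $B^{(2)}(z,J_2)$. Only the
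terms with $|l_2|\le b$ contribute to it. If $0<|l_2|\le b$ and
$l\ne\pm(a,b)$, then $|l_1/l_2-a/b|\ge b^{-2}\ge\sqrt5\,\Delta$, and hence
\begin{equation}
  \label{eq:gap}
  |l_1/l_2-\lambda|>1.2\,\Delta .
\end{equation}
Since $c\ne0$, the equation $w(z_0,0)=a/b$ has a unique small solution, and
$|z_0|=(1+o(1))\Delta/|\lambda c|$. For a small fixed $\eta>0$ and large $b$,
we have $|w-\lambda|\le1.15\,\Delta$ on the polydisc
\[
  |J_1|\le1.1|z_0|+\eta\Delta,\qquad |J_2|\le\eta\Delta ,
\]
and $|w-\lambda|\ge1.05\,\Delta$ on the part of it where
$|J_1|\ge1.1|z_0|-\eta\Delta$. It follows that $|l_1-l_2w|\ge0.05\,\Delta$ on
this part for $l=\pm(a,b)$. By (\ref{eq:gap}) the same bound holds on the whole
polydisc for all other $l\ne0$ with $|l_2|\le b$, the case $l_2=0$ being
trivial.

The terms with $l\ne\pm(a,b)$ thus contribute to $f$ a uniformly convergent
sum of holomorphic functions on $|z|\le1.1|z_0|$. Cauchy's inequalities in
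$J_1$ and $J_2$, applied to all terms, give
\begin{equation}
  \label{eq:circle}
  |f(z)|\le Cb\,\Delta^{-1}(\eta\Delta)^{-rb}\le\Delta^{-Cb}
  \qquad\text{on }|z|=1.1|z_0| .
\end{equation}
In the two terms $l=\pm(a,b)$, the power $J_2^{rb-1}$ arises only when
$\partial/\partial J_2$ acts on the leading monomial of $P_b$. Their
contribution to $f$ is exactly
\[
  -\frac{4rb^4\,2^{-(r+2)b}\,\tilde P_a(z)}{\omega_1\Omega(z)\,(a-b\,w(z,0))}.
\]
So $f$ has a single pole in the disc, a simple pole at $z_0$. We have
$|a|\sim|\lambda|b$, and (\ref{eq:Pm}) gives
$|\tilde P_a(z_0)|\ge|Q(z_0)|^{|a|}$ for large $b$. The residue $\Gamma$
therefore satisfies
\begin{equation}
  \label{eq:res}
  |\Gamma|\ge\Delta^{Cb}.
\end{equation}

\paragraph{Growth of the coefficients.}
By the residue theorem and (\ref{eq:circle}), the Taylor coefficients of $f$
obey
\[
  |f_n+\Gamma z_0^{-n-1}|\le\Delta^{-Cb}(1.1|z_0|)^{-n}.
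\]
Put $\ell=\log(1/\Delta)$ and $n=\lceil b\ell^2\rceil$. Then $b\ell=o(n)$, so
by (\ref{eq:res}) the right-hand side is negligible compared with
$|\Gamma z_0^{-n-1}|$, and
\[
  \log|f_n|\ge(1-o(1))\,n\ell .
\]
Now $f_n=B^{(2)}_\nu$ with $\nu=(n,rb-1)$ and $|\nu|=(1+o(1))n$. By
(\ref{eq:Delta}),
\[
  \log|\nu|=\log b+2\log\ell+O(1)\le\frac{\ell}{1+\tau'}+o(\ell).
\]
Hence $\ord B^{(2)}\ge1+\tau'$. Letting $\tau'$ tend to $\tau_{12}$ gives the
required bound.

The same argument applies to every pair $i<j$. Finally, if the series
$\sum\ep^n\nabla K_n(\alpha)$ had a positive radius of convergence for a set
of $\alpha$ of positive measure, the Remez inequality in $\alpha$ would give
$|B_\nu|\le C^{|\nu|}$. Consequently we have the following.

\begin{theorem}
\label{thm:poly}
Let $N\ge2$ and let $\omega_1,\dots,\omega_N$ be rationally independent. For
Lebesgue almost every homogeneous cubic potential $V$, and for almost every
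homogeneous quartic one, the Birkhoff normal form of (\ref{eq:osc}) satisfies
\[
  2\le1+\max_{i<j}\tau_{ij}\le\ord B\le1+\tau(\omega).
\]
In particular $B$ diverges, and $\ord B=1+\tau(\omega)$ when $N=2$. For such
$V$ and almost every $\alpha$, the RG equation
$\dot\beta=\omega+\sum\ep^n\nabla K_n(\alpha)$ diverges for all $\ep\ne0$.
\end{theorem}

The first step works in any finite-dimensional affine space of polynomial
perturbations, with terms of degree at least three, which contains the line
$V_\delta$. So the normal form also diverges for almost every $\delta$ in the
explicit family (\ref{eq:Vdelta}), and for almost every polynomial Hamiltonian
of any given degree at least three with the quadratic part of (\ref{eq:osc}).

\section{Summary and Discussions}
\label{sec:summary}

With the rule (\ref{eq:log}) for the constants of integration, the RG method
coincides with Hori's theory at all orders, whether or not the integrable part
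is linear. For a linear integrable part the common series generically has
Gevrey order $1+\tau(\omega)$. For two nonresonant oscillators, almost every
cubic or quartic potential already attains this order.

Two remarks of \cite{yn} can now be made precise. First, the secular terms of
higher degree in $t$ which come from a nonlinear $H_0$ do not separate the two
methods. Canonical perturbation theory removes them too, provided that the
average keeps the harmonics in $\Lambda$ on a whole neighbourhood of $I_*$.
Second, action-angle coordinates alone do not make the RG equation
Hamiltonian. The loss of this property, observed in Cartesian coordinates in
\cite{yn98}, also occurs in action-angle coordinates for the minimal scheme.

Our growth estimates concern linear $H_0$ and the logarithmic scheme. A
noncanonical scheme reparametrizes the actions, and its coefficients may grow
differently. For $N\ge3$ the two bounds of theorem \ref{thm:poly} differ in
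general, and we have not found the exact order for potentials of fixed degree.
The theorem also does not decide whether a particular potential belongs to the
exceptional null set, which contains the separable ones.

\section*{Appendix}

\paragraph{Fourier series of the oscillator.}
For $r=2$ the first-order normal form of $h$ is $\av{q^4}=\frac32J^2$. For
$r=1$ formula (\ref{eq:K2}) gives $-\frac{15}{4}J^2$. These yield the values
of $c$.

Take a small $J>0$, and regard $y=q^r$ as a function of $u=rt$ along the flow
of $h$. For both values of $r$ it has least period $2\pi/\Omega$ and satisfies
$y''=\text{const}-y-3y^2$. Hence $y'^2=-2(y-e_1)(y-e_2)(y-e_3)$ with
$e_3<e_2\le y\le e_1$. After a shift of $u$,
\[
  y=e_1-2\vartheta^2\mathsf k^2\operatorname{sn}^2(\vartheta u,\mathsf k),\qquad
  \vartheta^2=\frac{e_1-e_3}{2},\qquad
  \mathsf k^2=\frac{e_1-e_2}{e_1-e_3}.
\]
Let $\mathsf K$ be the complete elliptic integral and $\mathsf q$ the nome.
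Comparing periods gives $\vartheta=\mathsf K\Omega/\pi$. The classical
expansion \cite[section 22.11]{dlmf}
\[
  \mathsf k^2\operatorname{sn}^2v=\text{const}-\frac{2\pi^2}{\mathsf K^2}
  \sum_{m\ge1}\frac{m\,\mathsf q^m}{1-\mathsf q^{2m}}\cos\frac{m\pi v}{\mathsf K}
\]
then gives
\[
  y=\text{const}+4\Omega^2\sum_{m\ge1}
  \frac{m\,\mathsf q^m}{1-\mathsf q^{2m}}\cos(rm\Omega t).
\]
This is the formula for $P_m$ in (\ref{eq:Pm}), with $Q=\mathsf q^2$.

Since $y$ is analytic in the Birkhoff coordinates, $P_1$ is analytic in $J$.
From $q=\sqrt{2J}\sin\varphi+O(J)$ we get $P_1=2^{-r}J^r(1+O(J))$. Solving
$P_1=4\Omega^4Q/(1-Q)^2$ shows that $Q$ is analytic, with the stated leading
term, and (\ref{eq:Pm}) extends to complex $J$. For $r=1$, the formula for
$\tilde P_m$ follows from $q^2=-(\ddot q+q)/3$.

\paragraph{Upper bound for the normal form.}
We may assume $\tau(\omega)<\infty$, and take $\tau>\tau(\omega)$. At $\ep=1$
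we write the Hamiltonian (\ref{eq:osc}) as $\omega\cdot I+G(q,p)$, with $G$
analytic near the origin and of order at least four. For $r=2$ we take $G=V$.
For $r=1$ we first apply the time-one map of $S_1$, which does not change $B$.
Then $B=\omega\cdot I+\sum_nK_n[G]$.

The part of $K_n[G]$ of degree $m$ in $I$ vanishes unless $n<m$. It is the
coefficient of $\xi^{2m+2n-2}$ in $K_n[G_\xi]$, where
$G_\xi(q,p)=G(\xi q,\xi p)$. Choose for $\mathcal D$ a ball of small actions
with closure in the positive orthant, and choose $\rho$ small. Then $G_\xi$ is
holomorphic in $\xi$ and bounded in the norm $\|\cdot\|_0$ for $|\xi|<2$. By
(\ref{eq:upper}) and Cauchy's inequality in $\xi$, the part of $B$ of degree
$m$ is at most $C^mm!^{\,\tau+1}$ on a fixed complex ball. The coefficients of
a polynomial of degree $m$ are at most $C^m$ times its supremum on that ball.
Therefore $\ord B\le1+\tau$, and we let $\tau$ decrease to $\tau(\omega)$.

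\end{document}
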